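\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\NL}{\mathsf N}
\newcommand{\Lg}{\operatorname{lg}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Stochastic Navier--Stokes equations on the plane]
{Global solutions to stochastic Navier--Stokes equations on the plane with spatially homogeneous noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and path-by-path uniqueness for the Navier--Stokes equations on $\RR^2$ driven by a spatially homogeneous Gaussian noise. For space-time white noise, the result holds for almost every initial value under the enstrophy measure; this is the infinite volume counterpart of a theorem of Da Prato and Debussche. For coloured noise with finite enstrophy input, it holds for initial values with logarithmic growth, and in particular for smooth homogeneous Gaussian fields. The proof compares the growth rate of a truncated linear equation with the polynomial decay of the pressure kernel.
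\end{abstract}
\maketitle

\section{Introduction}

We consider the Navier--Stokes equations on the whole plane with a random force,
\begin{align}\label{ns}
&\partial_tu-\Delta u+\alpha u+\nabla\cdot(u\otimes u)+\nabla p=\dot W,\quad \nabla\cdot u=0,\quad (t,x)\in(0,T]\times\RR^2,\notag\\
&u(0,x)=u_0(x),\quad x\in\RR^2.
\end{align}
The friction coefficient $\alpha\ge0$ may vanish. The noise $\dot W$ is Gaussian, divergence free, white in time and homogeneous in space. It will first be white in space, and then coloured. Since the force does not decay, the solution has infinite energy and is in general unbounded in $x$.

Our goal is to construct a unique global solution of the integral equation
\begin{equation}\label{mild}
u=z-\cB(u\otimes u),\qquad z(t)=P_tu_0+\int_0^tP_{t-s}\,dW(s),\qquad \cB(F)(t)=\int_0^tK_{t-s}*F(s)\,ds .
\end{equation}
Here $P_t=e^{t(\Delta-\alpha)}$, $\Pi$ is the Leray projector, and $K_t$ is the kernel of $P_t\Pi\nabla\cdot$. This formulation fixes the pressure. For white noise, $u$ is a distribution and the product is defined by approximation (Definition \ref{def}).

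On the torus, the equation with space-time white noise is well understood. Albeverio and Cruzeiro \cite{AC} constructed solutions that preserve the Gaussian enstrophy measure. Da Prato and Debussche \cite{DD} obtained a unique global solution for almost every initial value; see also \cite{AF}, and \cite{HR} for solutions far from equilibrium. On the plane, Gubinelli and Turra \cite{GT} proved uniqueness in law for a hyperviscous equation that preserves the energy measure. The usual tools for singular equations in infinite volume do not apply to \eqref{ns}. There is no coercive term like the one in the $\Phi^4_2$ model \cite{MW}, and the exponential weights of \cite{HL} are ruled out because $K_t(x)$ decays only like $|x|^{-3}$.

A similar gap exists for smooth data and noise, which is the usual setting of homogeneous turbulence. Vishik and Fursikov \cite{VF} constructed homogeneous statistical solutions by compactness, and random forces are considered in \cite{CP,Ba}. That method does not give uniqueness. The deterministic theory of non-decaying solutions covers bounded velocities \cite{GMS,Ze,Ga} and, for the Euler equations, growing velocities with bounded vorticity \cite{CK}. The sample paths of a typical homogeneous Gaussian field belong to neither class. To our knowledge, uniqueness for \eqref{ns} has remained open for both types of noise.

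Theorems \ref{th-white} and \ref{th-col} answer these two questions. In informal terms:

\smallskip
{\em Equation \eqref{ns} has a global, probabilistically strong solution, which is unique path by path, in each of the following cases. (i) The noise is space-time white and $u_0$ is sampled from the enstrophy measure. (ii) The noise has finite enstrophy input, $u_0$ grows at most like a power of $\ln|x|$, and $\curl u_0$ grows at most like $(\ln|x|)^\gamma$ with $\gamma<1$.}
\smallskip

The method comes from the work of Millet and Sanz-Sol\'e \cite{MS} on stochastic wave equations with superlinear coefficients, which builds on \cite{DKZ}. One truncates the coefficient, computes how the exponential growth rate depends on the truncation level, and controls that level by moment estimates, Kolmogorov's lemma and stopping times. In \cite{MS} the level is the size of the solution, and the aim is to exclude blow-up. Here the level is the radius $e^n$ of a ball, and the aim is to exclude perturbations coming from infinity.

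On this ball, the equation linearised at $u$ has a growth rate $\lambda_n$, while the exterior acts through the pressure with strength $e^{-cn}$. A perturbation therefore stays small for a time of order $n/\lambda_n$. Uniqueness follows if $\sum_k2^k/\lambda_{2^k}=\infty$. We prove that $\lambda_n\le Cn\ln n$, which is just enough. For white noise, the usual estimate in a Besov space of negative order gives only $n^{1+\varepsilon}$.

Several other ideas are borrowed. The comparison of a Gronwall factor with polynomial errors on shrinking balls was used for Schr\"odinger equations on the line by Bourgain \cite{Bo} and by Bringmann and Staffilani \cite{BS}. The divergent series is an Osgood condition, as in \cite{Yu}. The decomposition $u=z+v$ is that of \cite{DD}. Following the flow of a drift is a familiar device in Schauder theory \cite{Si}, and the stationarity of a field seen from a tracer is classical \cite{PS}. Local energy estimates based on a vorticity bound are due to Zelik \cite{Ze}; see also \cite{Ga}.

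Section \ref{s-pre} fixes the notion of solution, and Section \ref{s-uni} contains a deterministic uniqueness theorem. Sections \ref{s-white} and \ref{s-col} verify its hypothesis for the two noises. Examples are given in Section \ref{s-ex}, and two standard lemmas are collected in Section \ref{s-app}.

Two limitations should be stated. For white noise we treat only equilibrium initial values, as in \cite{DD}. For coloured noise we do not reach the full class of \cite{VF}, in which only the mean energy and dissipation are assumed to be finite.

\section{Preliminaries and notations}\label{s-pre}

We write $\la x\ra=1+|x|$, $\Lg(x)=\ln(e+|x|)$, $B_R=B(0,R)$ and $f\odot g=f\otimes g+g\otimes f$. For $p<\infty$, $\|\cdot\|_p$ is the norm of $L^p(\Omega)$, while $\|\cdot\|_\infty$ is the supremum norm in space. Constants $C,c$ may change from line to line and may depend on $T$ and $\alpha$.

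Fix a smooth radial function $\chi$ with $1_{B_1}\le\chi\le1_{B_2}$, and set $\chi_n=\chi(e^{-n}\,\cdot)$. Let $S_J$, $J\ge0$, be the Fourier multiplier $\chi(2^{-J}k)$. Set $\Delta_{-1}=S_0$ and $\Delta_j=S_{j+1}-S_j$ for $j\ge0$. Thus $\Delta_j$ involves only frequencies $|k|\le2^{j+2}$.

The kernel $K_t$ is given by
\[
K_t*F=e^{-\alpha t}\Big(\nabla\cdot e^{t\Delta}F+\int_t^\infty\nabla\,\nabla\cdot\nabla\cdot e^{r\Delta}F\,dr\Big).
\]
It annihilates constant matrices. If $c\in\RR^2$ and $w$ is divergence free with $|w|\le C\la x\ra^{3/4}$, then
\begin{equation}\label{gal}
K_t*(c\odot w)=c\cdot\nabla P_tw .
\end{equation}
We shall use the classical bounds (see \cite[Chapter 11]{LR} and \cite[Chapter 2]{BCD})
\begin{equation}\label{ker}
|K_t(x)|\le\frac{C}{(\sqrt t+|x|)^{3}},\qquad |\Delta_{-1}K_t(x)|\le\frac{C}{\la x\ra^{3}},\qquad
|\Delta_jK_t(x)|\le\frac{C2^{3j}e^{-c4^jt}}{\la2^jx\ra^{4}}\quad(j\ge0).
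\end{equation}

A {\em weight} is a positive function such that $\rho(x)\le\rho(y)\la x-y\ra^{3/4}$. The space $\cC^s(\rho)$ has the norm $\|f\|_{s,\rho}=\sup_j2^{js}\|\rho\Delta_jf\|_\infty$. The following estimates hold with constants independent of the weights:
\begin{align}
\|f\|_{s,\rho}&\asymp\sup_x\rho(x)\|f\|_{C^s(B(x,1))},&&0<s<1,\label{hol}\\
\|fg\|_{r,\rho\rho'}&\le C\|f\|_{r,\rho}\|g\|_{s,\rho'},&&-s<r<0,\label{prod}\\
\|K_t*F\|_{s,\rho}&\le Ct^{-(1+s-r)/2}\|F\|_{r,\rho},&&r\le s,\ 0<t\le T.\label{sch}
\end{align}
The first two are the weighted forms of standard facts \cite[Chapter 2]{BCD}, and the third follows from \eqref{ker}. By \eqref{sch}, if $F$ is bounded in $\cC^{-1/8}(\rho)$ on $[0,T]$, then
\begin{equation}\label{time}
\|\cB(F)(t)\|_{1/2,\rho}+|t-t'|^{-1/4}\|\rho(\cB(F)(t)-\cB(F)(t'))\|_\infty\le C\sup_{s\le T}\|F(s)\|_{-1/8,\rho}.
\end{equation}

Let $\HH$ be the weighted Sobolev space with $\|f\|_\HH^2=\sum_j2^{-8j}\int|\Delta_jf|^2\la x\ra^{-3}dx$. Define $\HH'$ in the same way with $2^{-6j}$ and $\la x\ra^{-5/2}$; it embeds compactly in $\HH$. Set
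\[
\EE_T=C([0,T];\HH),\qquad a=1/100,\qquad \cX^s_T=L^\infty\big([0,T];\cC^s(\la x\ra^{-a})\big).
\]

\begin{definition}\label{def}
Let $z\in\EE_T\cap\cX_T^{-1/8}$. An element $u$ of $\EE_T$ is a {\em solution on $[0,T]$ with datum $z$} if $u-z\in\cX_T^{1/4}$ and, for every $j$,
\[
\lim_{J\to\infty}\Delta_j\big[u-z+\cB(S_Ju\otimes S_Ju)\big]=0\quad\text{in }L^1_{\rm loc}([0,T]\times\RR^2).
\]
\end{definition}

A continuous function that satisfies \eqref{mild} and $|u|\le C\la x\ra^{a/2}$ is a solution in this sense. For white noise, expanding $S_J(z+v)\otimes S_J(z+v)$ gives the formulation of \cite{DD} with the Wick square of $z$, because $\cB$ annihilates the renormalisation constant.

\section{A deterministic uniqueness theorem}\label{s-uni}

\subsection{Qualitative estimates for a truncated linear equation}
The next proposition gives the growth rate in terms of three parts of the coefficient. The first may be large but varies slowly, the second is bounded, and the third is rough.

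\begin{prop}\label{lin}
Let $m\ge1$, $\lambda\ge3$, $D\ge\lambda^m$, $x_0\in\RR^2$ and $\rho(x)=\la(x-x_0)/D\ra^{-1/2}$. On an interval $[s,s']$ of length at most $1$, let $U=b+y+h$, where
\[
\|b\|_\infty\le\lambda^m,\qquad\|\nabla b\|_\infty\le\frac{\lambda}{\ln\lambda},\qquad\|y\|_\infty\le\sqrt\lambda,\qquad\|h\|_{-1/8,1}\le1 .
\]
Let $w$ be continuous, divergence free and bounded in $\cC^{1/4}(\rho)$. Suppose that
\[
w(t)=P_{t-s}w(s)-\int_s^tK_{t-r}*(U\odot w+F)(r)\,dr,\qquad t\in[s,s'].
\]
There are constants $C,M$, depending only on $m$ and $\alpha$, such that
\[
\|w(t)\|_{1/4,\rho}\le C\lambda e^{M\lambda(t-s)}\Big(\|w(s)\|_{1/4,\rho}+\sup_{r}\|F(r)\|_{-1/8,\rho}\Big).
\]
\end{prop}

\begin{proof}
Let $Q$ range over the identity and the operators $\lambda^{-1/8}2^{j/4}\Delta_j$, $j\ge0$. Set $[f]=\sup_Q\|\rho Qf\|_\infty$. Then $c[f]\le\|f\|_{1/4,\rho}\le C\lambda^{1/8}[f]$. By \eqref{ker}, $2^{j/4}|\Delta_jK_\tau(\xi)|\le C(\sqrt\tau+|\xi|)^{-13/4}$ for $j\ge0$, and hence
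\begin{equation}\label{QK}
|QK_\tau(\xi)|\le C\big(1+(\lambda\tau)^{-1/8}\big)(\sqrt\tau+|\xi|)^{-3}.
\end{equation}

Fix $(t,x)$. Solve $\dot X(r)=b(r,X(r))$ with $X(t)=x$, and put $c(r)=\dot X(r)$. Since $|X(r)-x|\le D$, we have $\rho(X(r))\asymp\rho(x)$. Differentiating $r\mapsto[P_{t-r}Qw(r)](X(r))$ and using \eqref{gal}, we get
\begin{equation}\label{frame}
Qw(t,x)=[P_{t-s}Qw(s)](X(s))-\int_s^t\big[QK_{t-r}*\big((U-c)\odot w+F\big)(r)\big](X(r))\,dr .
\end{equation}

Write $\tau=t-r$. By \eqref{QK}, the contribution of $b-c+y$ to the integrand, multiplied by $\rho(x)$, is at most
\[
C\big(1+(\lambda\tau)^{-1/8}\big)[w(r)]\int_{\RR^2}\frac{\sqrt\lambda+\min(\lambda|\xi|/\ln\lambda,\ \lambda^m)}{(\sqrt\tau+|\xi|)^3}\,\la\xi/D\ra^{1/2}\,d\xi .
\]
In this integral, the term $\sqrt\lambda$ gives at most $C\sqrt{\lambda/\tau}$, and so does the minimum on $|\xi|\le\lambda^{-1/2}$. On $\lambda^{-1/2}\le|\xi|\le\lambda^m$ the minimum gives at most $C(\lambda/\ln\lambda)\ln(\lambda^{m+1/2})\le C\lambda$. On $|\xi|\ge\lambda^m$ it gives at most $C$. The integral is therefore bounded by $C\lambda(1+(\lambda\tau)^{-1/2})$.

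By \eqref{prod} and \eqref{sch}, the contribution of $h$ is at most
\[
C\tau^{-11/16}\lambda^{1/8}[w(r)]\le C\lambda(\lambda\tau)^{-11/16}[w(r)],
\]
and that of $F$ is at most $C\tau^{-11/16}\|F(r)\|_{-1/8,\rho}$. Consequently,
\[
[w(t)]\le C[w(s)]+C\sup_r\|F(r)\|_{-1/8,\rho}+C\int_s^t\lambda\big(1+(\lambda(t-r))^{-11/16}\big)[w(r)]\,dr .
\]
Let $\mathcal N=\sup_te^{-M\lambda(t-s)}[w(t)]<\infty$, with $M\ge1$. The last integral is at most $CM^{-5/16}e^{M\lambda(t-s)}\mathcal N$. For $M$ large it can be absorbed, which proves the result.
\end{proof}

\subsection{Uniqueness under a logarithmic growth condition}
We introduce the following condition on a solution $u$.

\smallskip\noindent
{\bf (G)} There is $m\ge1$ such that, for all large integers $n$, we can write $\chi_nu=b+y+h$ on $[0,T]$ with
\[
\|b\|_\infty\le n^m,\qquad\|\nabla b\|_\infty\le mn,\qquad\|y\|_\infty\le m\sqrt{n\ln n},\qquad\|h\|_{-1/8,1}\le1 .
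\]

\begin{theorem}\label{uni}
If a solution on $[0,T]$ with datum $z$ satisfies {\bf (G)}, then there is no other solution with this datum.
\end{theorem}

The other solution is not assumed to satisfy {\bf (G)}.

\begin{proof}
Let $u$ satisfy {\bf (G)}, let $u'$ be any solution, and set $w=u'-u\in\cX_T^{1/4}$. We have $S_Ju\to u$ and $S_Jw\to w$ in the weighted spaces of orders $-1/7$ and $1/5$, respectively. By \eqref{prod} we may pass to the limit in Definition \ref{def}, and we obtain
\[
w=-\cB(u\odot w+w\otimes w).
\]
Both products are bounded in $\cC^{-1/8}(\la x\ra^{-2a})$. Hence $w$ is divergence free, $w(0)=0$, and by \eqref{time},
\begin{equation}\label{wt}
|w(t,x)-w(t',x)|\le C\la x\ra^{2a}|t-t'|^{1/4}.
\end{equation}
Constants in this proof may depend on $u$ and $u'$. Let $\mathcal W(t,x)=\|w(t)\|_{C^{1/4}(B(x,1))}$, and denote by $\mathcal P(s,n)$ the property
\[
\mathcal W(t,x)\le e^{-n/10}\quad\text{for all }t\le s\wedge T\text{ and }|x|\le e^n .
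\]
We claim that there is $c_0>0$ such that, for all large $n$ and all $s\in[0,T)$,
\begin{equation}\label{claim}
\mathcal P(s,n)\ \Longrightarrow\ \mathcal P(s+c_0/\ln n,\ n/2).
\end{equation}
This implies the theorem. Indeed, $\mathcal P(0,2^k)$ holds for every $k$. Since $\sum_k1/\ln2^k=\infty$, iterating \eqref{claim} from a sufficiently large $k$ gives $\mathcal P(T,2^{k_0})$ for every large $k_0$. Thus $w=0$.

To prove \eqref{claim}, assume $\mathcal P(s,n)$ and set
\[
\lambda=4m^2n\ln n,\qquad D=e^{n/4},\qquad c_0=(160Mm^2)^{-1},\qquad s'=(s+c_0/\ln n)\wedge T,
\]
with $M$ as in Proposition \ref{lin}. Then $M\lambda(s'-s)\le n/40$.

\smallskip\noindent{\em A local estimate.}
Let $|x_0|\le e^n/2$ and $t_*\in[s,s']$. We show that
\begin{equation}\label{loc}
|w|\le1\text{ on }[s,t_*]\times B(x_0,2D^2)\quad\Longrightarrow\quad\sup_{s\le t\le t_*}\mathcal W(t,x_0)\le e^{-n/20}.
\end{equation}
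Put $\theta=\chi((\cdot-x_0)/D^2)$. Then $u\odot w+w\otimes w=U\odot w+F$, where
\[
U=\chi_nu+\tfrac12\theta w,\qquad F=(1-\chi_n)\,u\odot w+(1-\theta)\,w\otimes w .
\]
If we include $\theta w/2$ in the bounded part, {\bf (G)} shows that $U$ satisfies the hypotheses of Proposition \ref{lin} for $n$ large.

Both $1-\chi_n$ and $1-\theta$ vanish on $B(x_0,D^2)$. For $|x-x_0|\ge D^2-1$,
\[
\rho(x)\la x\ra^{2a}\le CD^{-1/2}e^{2an}\le Ce^{-n/10}.
\]
By \eqref{hol} and \eqref{prod}, $\|F\|_{-1/8,\rho}\le Ce^{-n/10}$. The same inequality for the weight, together with $\mathcal P(s,n)$, gives $\|w(s)\|_{1/4,\rho}\le Ce^{-n/10}$. Proposition \ref{lin} now yields $\mathcal W(t,x_0)\le C\lambda e^{n/40-n/10}$, which proves \eqref{loc}.

\smallskip\noindent{\em Removing the bound on $w$.}
Divide $[s,s']$ into $\lceil e^{n/4}\rceil$ equal intervals with endpoints $t_i$. Set $r_i=e^n/2-2iD^2$, and note that $r_i\ge e^n/4$ for $n$ large. We show by induction that $\mathcal W\le e^{-n/20}$ on $[s,t_i]\times B_{r_i}$.

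This holds for $i=0$. Suppose it holds for $i$. By \eqref{wt}, on $[s,t_{i+1}]\times B_{r_i}$,
\[
|w|\le e^{-n/20}+Ce^{n/50-n/16}\le1 .
\]
Then \eqref{loc} applies to every $x_0\in B_{r_{i+1}}$ with $t_*=t_{i+1}$, and the induction is complete. Since $e^{n/2}\le e^n/4$, we obtain \eqref{claim}.
\end{proof}

\section{The equation driven by space-time white noise}\label{s-white}

In this section $\dot W=\sqrt2\,\Pi\xi$, where $\xi$ is an $\RR^2$-valued space-time white noise. Other values of the viscosity and of the amplitude reduce to this case by scaling.

Let $\mu$ be the law of the centred Gaussian field $\phi$ with covariance $(\alpha-\Delta)^{-1}\Pi$. For $\alpha=0$, this determines $\phi$ only up to a constant vector, which we fix by requiring $S_0\phi(0)=0$. In that case $\curl\phi$ is a white noise on $\RR^2$. We call $\mu$ the enstrophy measure, and we write $\NL(u)=\Pi\nabla\cdot(u\otimes u)$.

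\subsection{Galerkin approximations}
For $L\ge8$, let $H_L$ be the space of real, divergence free trigonometric polynomials with frequencies $k\in\frac{2\pi}L\mathbb Z^2$, $0<|k|\le L$. We give it the $L^2$ norm of a period cell, and denote by $\pi_L$ the projection onto $H_L$. Let $W^L$ be a standard Brownian motion in $H_L$. On $H_L\oplus\RR^2$, consider
\begin{equation}\label{galk}
du=\big[(\Delta-\alpha)u-\pi_L\NL(u)\big]dt+\sqrt2\,dW^L .
\end{equation}
The vector field $\pi_L\NL$ preserves Lebesgue measure on $H_L$, the energy and the enstrophy. Hence solutions are global, and the Gaussian measure $\tilde\mu_L$ on $H_L$ with covariance $(\alpha-\Delta)^{-1}$ is invariant (see \cite{AC,DD}).

If $\alpha>0$, set $\mu_L=\tilde\mu_L$. If $\alpha=0$, let $\mu_L$ be the image of $\tilde\mu_L$ under $\phi\mapsto\phi-S_0\phi(0)$. Let $u^L$ solve \eqref{galk} with initial law $\mu_L$. Let $z^L$ solve the linear equation with the same initial value and noise, and set $v^L=u^L-z^L$. No constant below depends on $L$.

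\begin{lemma}\label{gauss}
Let $\phi$ have law $\mu_L$ and let $p\ge2$. Then
\begin{align}
&\|\Delta_j\phi(x)\|_p\le C\sqrt{p\Lg(x)},\quad\|\nabla\Delta_j\phi(x)\|_p\le C\sqrt p\,2^j,\quad\|(S_J-S_0)\phi(x)\|_p\le C\sqrt{pJ},\label{g1}\\
&\|\Delta_j\NL(\phi)(x)\|_p\le Cp(j+2)2^j\Lg(x),\label{g2}\\
&\|\Delta_j[\NL(\phi)-\NL(S_J\phi)](x)\|_p\le Cp\,4^j2^{-J}\qquad\text{if }J\ge j+6.\label{g3}
\end{align}
\end{lemma}

\begin{proof}
Write $\phi=b+y$ with $b=S_0\phi$. The field $y$ is homogeneous, and its mode $k$ has variance at most $CL^{-2}\la k\ra^{-2}$. The variance of $b(x)$ is bounded if $\alpha>0$. If $\alpha=0$, it is at most
\[
CL^{-2}\sum_{0<|k|\le2}|e^{ik\cdot x}-1|^2|k|^{-2}\le C\Lg(x).
\]
The bounds \eqref{g1} follow by computing variances.

By \eqref{ker}, $\Delta_j\NL(\phi)$ is the convolution of $S_{j+2}(\phi\otimes\phi-E[y\otimes y])$ with a kernel of mass at most $C2^j$. In the cross terms we may replace $y$ by $S_{j+6}y$. Thus \eqref{g1} and H\"older's inequality bound the terms that contain $b$ by the right-hand side of \eqref{g2}. For the remaining term, Wick's formula gives
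\[
E\big|S_{j+2}(y\otimes y-E[y\otimes y])(x)\big|^2\le CL^{-4}\sum_{|k+k'|\le2^{j+3}}\la k\ra^{-2}\la k'\ra^{-2}\le C(j+2)^2 .
\]
In the second Wiener chaos, $\|\cdot\|_p\le Cp\|\cdot\|_2$. This proves \eqref{g2}.

In \eqref{g3}, the terms that contain $b$ cancel, and the last sum is restricted to $|k|,|k'|\ge2^{J-1}$. It is then at most $C4^{j-J}$.
\end{proof}

For $\alpha=0$, the law of $u^L(t)$ is known only in a moving frame.

\begin{lemma}\label{mov}
We can write
\[
u^L(t,x)=\hat u(t,x-Y(t))+V(t),
\]
where $\hat u(t)$ has law $\mu_L$ for each $t$, and $\|Y(t)\|_p+\|V(t)\|_p\le Cp$ for $t\le T$ and $p\ge2$.
\end{lemma}

\begin{proof}
For $\alpha>0$, take $Y=V=0$. Let $\alpha=0$, and let $\tilde u$ be a stationary solution with law $\tilde\mu_L$. Solve $\dot X=S_0\tilde u(t,X)$ with $X(0)=0$, and set
\[
\hat u(t)=\tilde u(t,X(t)+\cdot)-\dot X(t),\qquad V(t)=\dot X(t)-\dot X(0),\qquad Y(t)=\int_0^tV(s)\,ds .
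\]
The flow of $S_0\tilde u$ preserves Lebesgue measure on the torus, and the law of $\tilde u$ is translation invariant. Averaging over the starting point of $X$ shows that $\tilde u(t,X(t)+\cdot)$ has law $\tilde\mu_L$. Hence $\hat u(t)$ has law $\mu_L$.

Next, $\hat u(t,x-Y(t))+V(t)=\tilde u(t,x+t\dot X(0))-\dot X(0)$. Since $\NL(u+c)=\NL(u)+c\cdot\nabla u$, this field solves \eqref{galk} with a translated noise. That noise is again a Brownian motion independent of the initial value, so the field is a realisation of $u^L$.

Finally, by It\^o's formula,
\[
dV=\big[\Delta S_0\hat u-S_0\NL(\hat u)\big](t,0)\,dt+d\mathcal M,
\]
where $\mathcal M$ is a continuous martingale whose bracket is at most $Ct$. The moment bounds follow from \eqref{g1} and \eqref{g2}.
\end{proof}

\subsection{Qualitative moment estimates}

\begin{prop}\label{mom}
Let $p\ge4$ and $L\ge2^{j+2}$. Let $\zeta=(t,x)$ and $\zeta'$ belong to $[0,T]\times\RR^2$, with $|\zeta-\zeta'|\le1$. For $f=z^L$ and $f=v^L$,
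\begin{align}
&\|\Delta_jz^L(\zeta)\|_p+2^{j/2}\|\Delta_jv^L(\zeta)\|_p\le Cp^2\Lg(x),\label{m1}\\
&\|\Delta_jf(\zeta)-\Delta_jf(\zeta')\|_p\le Cp^24^j\Lg(x)\,|\zeta-\zeta'|^{1/2},\label{m2}\\
&\|\nabla S_0u^L(\zeta)\|_p\le C\sqrt p,\qquad\|(S_J-S_0)u^L(\zeta)\|_p\le C\sqrt{pJ}\,2^{J/p},\label{m3}\\
&\big\|\Delta_j[v^L+\cB(S_Ju^L\otimes S_Ju^L)](\zeta)\big\|_4\le C(j)2^{-J}\qquad\text{if }J\ge j+6.\label{m4}
\end{align}
\end{prop}

\begin{proof}
We first record the effect of the random shift $Y=Y(t)$. Let $g$ be a random function with frequencies in $B_\Theta$, $\Theta\ge1$. Then $g=\Theta^2\psi(\Theta\,\cdot)*g$ for a fixed Schwartz function $\psi$. By H\"older's inequality,
\[
|g(x-Y)|\le C\Theta^{1/p}\la Y\ra^{3/(2p)}\Big(\int|g(x-y)|^{2p}\la y\ra^{-3}dy\Big)^{1/(2p)} .
\]
Since $E\la Y\ra^3\le C$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{shift}
\|g(x-Y)\|_p\le C\Theta^{1/p}\Big(\int\|g(x-y)\|_{2p}^{2p}\,\la y\ra^{-3}dy\Big)^{1/(2p)}.
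\end{equation}
The last factor is at most $CA$ if $\|g(y)\|_{2p}\le A$ for all $y$. It is at most $CAp\Lg(x)$ if $\|g(y)\|_{2p}\le A\Lg(y)$ for all $y$.

Lemma \ref{mov}, \eqref{g1} and \eqref{shift} prove \eqref{m3}. Moreover,
\[
\NL(u^L)(t,x)=\big[\NL(\hat u)+V\cdot\nabla\hat u\big](t,x-Y).
\]
Since $(j+2)2^{j/p}\le C2^{j/2}$, we obtain $\|\Delta_j\NL(u^L)(t,x)\|_p\le Cp^22^{3j/2}\Lg(x)$.

As $L\ge2^{j+2}$, we have $v^L(0)=0$ and
\begin{equation}\label{veq}
\partial_t\Delta_jv^L=(\Delta-\alpha)\Delta_jv^L-\Delta_j\NL(u^L).
\end{equation}
For $j\ge0$, $P_\tau$ acts on the $j$-th block through a kernel bounded by $C4^je^{-c4^j\tau}\la2^jx\ra^{-4}$. Duhamel's formula therefore gains a factor $4^{-j}$, which proves \eqref{m1} for $v^L$. Each space derivative costs a factor $2^j$, so \eqref{veq} gives \eqref{m2} for $v^L$.

The block $\Delta_jz^L$ is Gaussian with variance at most $C\Lg(x)$. It solves \eqref{veq} with the last term replaced by a noise whose variance per unit time is at most $C4^j$. This gives \eqref{m1} and \eqref{m2} for $z^L$.

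Finally, for $J\ge j+6$,
\[
\Delta_j[\NL(u^L)-\NL(S_Ju^L)](t,x)=\Delta_j[\NL(\hat u)-\NL(S_J\hat u)](t,x-Y).
\]
Hence \eqref{m4} follows from \eqref{g3}, \eqref{shift} and \eqref{veq}.
\end{proof}

\subsection{Uniform bounds}

\begin{prop}\label{unifw}
Let $(z,u)$ be a random element of $\EE_T^2$ and set $v=u-z$. Suppose that $z,u,v$ satisfy \eqref{m1}--\eqref{m4} for all $j$. Then, almost surely, $u$ is a solution with datum $z$ and satisfies {\bf (G)}.
\end{prop}

\begin{proof}
Apply Lemma \ref{kol} to $\Delta_jz$ and to $2^{j/2}\Delta_jv$, with $p=n$, $R=2e^n$, $A=Cn^3$ and $\Theta=2^{5(j+1)}$. By Chebyshev's inequality, their suprema on $[0,T]\times B_{2e^n}$ exceed $Cn^32^{16(j+1)/n}$ with probability at most $e^{-n}2^{-j}$. By the Borel--Cantelli lemma, there is an almost surely finite $C'$ such that
\begin{equation}\label{as}
|\Delta_jz(t,x)|+2^{j/2}|\Delta_jv(t,x)|\le C'2^{j/16}\Lg(x)^3\qquad\text{for all }j,\ t\le T,\ x\in\RR^2 .
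\end{equation}
In particular $z\in\cX_T^{-1/8}$ and $v\in\cX_T^{1/4}$. The bounds \eqref{m4} are summable in $J$, so the limit in Definition \ref{def} holds almost surely.

To check {\bf (G)}, choose $J$ with $n^{64}\le2^J<2n^{64}$, and set
\[
b=\chi_nS_0u,\qquad y=\chi_n(S_J-S_0)u,\qquad h=\chi_n(u-S_Ju).
\]
Apply Lemma \ref{kol} with $p=n$ to $\nabla S_0u$ and to $(S_J-S_0)u$. By \eqref{m3}, we may take $A=C\sqrt n$ and $A=C\sqrt{n\ln n}$, respectively. By \eqref{m2}, we may take for $\Theta$ a fixed power of $n$, so that $(\Theta^3R^2)^{1/n}\le C$. Almost surely, for large $n$, it follows that
\[
|\nabla S_0u|\le C\sqrt n,\qquad|(S_J-S_0)u|\le C\sqrt{n\ln n}\qquad\text{on }[0,T]\times B_{2e^n}.
\]
Together with \eqref{as}, this gives the required bounds on $b$ and $y$.

With $\rho=\la e^{-n}x\ra^{-1/2}$, \eqref{as} yields $\|u\|_{-1/16,\rho}\le CC'n^3$. By \eqref{prod},
\[
\|h\|_{-1/8,1}\le C\|u-S_Ju\|_{-1/8,\rho}\le CC'2^{-J/16}n^3\le CC'/n ,
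\]
which is at most $1$ for large $n$.
\end{proof}

\subsection{Existence and uniqueness of a global solution}

\begin{theorem}\label{th-white}
Let $\alpha\ge0$ and $\dot W=\sqrt2\,\Pi\xi$. Let $u_0$ have law $\mu$ and be independent of $\xi$, and define $z$ by \eqref{mild}. There is a process $u$, adapted to the completed filtration generated by $u_0$ and $W$, with the following properties.
\begin{enumerate}
\item Almost surely, for every $T>0$, $u$ is a solution on $[0,T]$ with datum $z$, and it is the only one.
\item If $\alpha>0$, then $u$ is stationary in time and $u(t)$ has law $\mu$.
\end{enumerate}
In particular, \eqref{ns} has a unique global solution for $\mu$-almost every deterministic initial value.
\end{theorem}

\begin{proof}
Fix $T$ and take $L=2^{i+3}$. By \eqref{m1} and \eqref{m2} with $p=4$, the processes $f=S_iz^L$ and $f=S_iu^L$ satisfy
\[
E\|f(0)\|_{\HH'}^4\le C,\qquad E\|f(t)-f(s)\|_{\HH'}^4\le C|t-s|^2 .
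\]
Hence the laws of $(S_iz^L,S_iu^L)$ are tight in $\EE_T^2$. Let $\pi$ be a limit point.

The covariances of the blocks of $z^L$ are Riemann sums of bounded, compactly supported functions, continuous away from $k=0$. They converge to the covariances of the blocks of $z$. Thus the first marginal of $\pi$ is the law of $z$.

Each quantity in \eqref{m1}--\eqref{m4} is a continuous function on $\EE_T^2$; for \eqref{m4} this follows from \eqref{ker} and the choice of the weight in $\HH$. Each is unaffected by $S_i$ once $i$ is large. By Fatou's lemma, \eqref{m1}--\eqref{m4} hold under $\pi$. Proposition \ref{unifw} and Lemma \ref{yw} now give (1) on $[0,T]$, and uniqueness makes the solutions for different $T$ consistent.

If $\alpha>0$, each $u^L$ is stationary with law $\mu_L$, and (2) follows by passing to the limit. The last assertion is Fubini's theorem.
\end{proof}

\section{The equation driven by coloured noise}\label{s-col}

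We now make the following assumptions.

\smallskip\noindent
{\bf (h1)} $W$ is a spatially homogeneous, divergence free Wiener process, and the trace $\Gamma$ of its spectral measure satisfies $\int(1+|k|^2)\,\Gamma(dk)<\infty$. Equivalently, $E|W(1,0)|^2+E|\nabla W(1,0)|^2<\infty$.

\smallskip\noindent
{\bf (h2)} The initial value $u_0$ is independent of $W$, continuous and divergence free. There are $m\ge1$, $\gamma\in[1/2,1)$ and an almost surely finite $C_0$ such that
\[
|u_0(x)|\le C_0\Lg(x)^m,\qquad|\curl u_0(x)|\le C_0\Lg(x)^\gamma .
\]

By conditioning on bounds for $C_0$, we may assume that it is deterministic. Set $q=2m+4$. Constants in this section may depend on $C_0,m,\gamma,\Gamma$, but not on the parameters $L,N,n$ introduced below.

Let $\varphi$ be a smooth radial probability density supported in $B_1$, and set $\varphi_r=r^{-2}\varphi(\cdot/r)$. We have $\varphi_{1/2}-\varphi_1=\Delta g$ for some smooth $g$ supported in $B_1$. If $u$ is divergence free and $\omega=\curl u$, then $\Delta u=\nabla^\perp\omega$. H\"older's inequality therefore gives, for $n\ge4$ and $i=0,1$,
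\begin{equation}\label{dy}
|\nabla^i(\varphi_{r/2}-\varphi_r)*u(x)|\le Cr^{1-i-2/n}\|\omega\|_{L^n(B(x,r))}.
\end{equation}
Summing over dyadic scales,
\begin{equation}\label{dy2}
|u(x)-\varphi_r*u(x)|\le Cr^{1-2/n}\|\omega\|_{L^n(B(x,r))}.
\end{equation}

\subsection{Qualitative moment estimates}
Write $u_0=\nabla^\perp\psi$ and $W=\nabla^\perp\Psi$, with stream functions that vanish at $x=0$. For $L\ge1$, set
\[
u_0^L=\varphi_{1/L}*\nabla^\perp\big(\chi(\cdot/L)\psi\big),\qquad W^L=\varphi_{1/L}*\nabla^\perp\big(\chi(\cdot/L)\Psi\big).
\]
These fields are smooth and compactly supported in space. We have $|\psi(x)|\le C|x|\Lg(x)^m$ and $\|\Psi(1,x)\|_2\le C|x|$. Hence $u_0^L$ satisfies {\bf (h2)} uniformly in $L$, and
\begin{equation}\label{WL}
\sup_{L,x}E\big(|W^L(1,x)|^2+|\nabla W^L(1,x)|^2\big)<\infty .
\end{equation}

The classical two-dimensional theory, applied pathwise after subtracting $W^L$, gives a global adapted solution $u^L$ with these data. It is continuous in time with values in every space $H^s(\RR^2)$. Let $\omega^L=\curl u^L$, and let $z^L$ be the corresponding linear solution.

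For an integer $N$, define
\[
\Lambda(x)=\ln(e^N+|x|),\qquad\tau=\inf\Big\{t\ge0:\ \sup_x\frac{|u^L(t,x)|}{\Lambda(x)^q}\ge1\Big\}\wedge T .
\]
We take $N$ large enough that $|u_0^L|\le\Lambda^q/2$ and that $4n^q\le e^n$ for all $n\ge N$.

\begin{prop}\label{vort}
There is a constant $C_1$ such that, with probability at least $1-4e^{-N}$,
\begin{equation}\label{good}
|z^L|\le C_1\Lambda^m\ \text{ on }[0,T]\times\RR^2,\qquad\sup_{t\le\tau}\|\omega^L(t)\|_{L^n(B_{e^n})}\le C_1n^\gamma\ \text{ for all }n\ge N .
\end{equation}
\end{prop}

\begin{proof}
We have $|P_tu_0^L|\le C\Lambda^m$. By \eqref{WL} and Minkowski's inequality, the Gaussian field $z^L-P_tu_0^L$ has bounded variance, and its increments have variance at most $C|\zeta-\zeta'|$. Apply Lemma \ref{kol} with $p=n$ and $R=e^n$. It shows that this field is at most $C\sqrt n$ on $[0,T]\times B_{e^n}$, except on an event of probability $e^{-n}$. Summing over $n\ge N$ gives the first bound.

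Fix $n\ge N$. Let $\eta(x)=(1+e^{-2n}|x|^2)^{-3/2}$ and $I(t)=\int\eta\,|\omega^L(t)|^ndx$. We have $|\Delta\eta|\le C\eta$ and $|\nabla\eta|\le C\eta/(e^n+|x|)$, so $|u^L\cdot\nabla\eta|\le C\eta$ up to time $\tau$. The vorticity satisfies
\[
d\omega^L=(\Delta\omega^L-\alpha\omega^L-u^L\cdot\nabla\omega^L)\,dt+d\curl W^L .
\]
By It\^o's formula and \eqref{WL}, the drift of $I$ on $[0,\tau]$ is at most
\[
\int(\Delta\eta+u^L\cdot\nabla\eta)|\omega^L|^n+Cn^2\int\eta\,|\omega^L|^{n-2}\le C_2\,n\,(I+e^{2n}n^{n/2}).
\]
Here we used $n|\omega|^{n-2}\le|\omega|^n+n^{n/2}$. Thus $e^{-C_2nt}(I(t)+e^{2n}n^{n/2})$, stopped at $\tau$, is a nonnegative supermartingale.

Its initial value is at most $(Cn^\gamma)^n$. Indeed,
\[
\Lg(e^nx)^{\gamma n}\le(n+\Lg(x))^{\gamma n}\le n^{\gamma n}(e+|x|)^\gamma,
\]
and the last function is integrable against $(1+|x|^2)^{-3/2}$. The maximal inequality gives $P(\sup_{t\le\tau}I(t)>(Cn^\gamma)^n)\le e^{-n}$ for a suitable $C$. Since $\eta\ge1/3$ on $B_{e^n}$, summing over $n\ge N$ completes the proof.
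\end{proof}

\subsection{Uniform bounds}

\begin{prop}\label{vel}
For $N$ large enough, independently of $L$, we have $\tau=T$ on the event \eqref{good}.
\end{prop}

\begin{proof}
We omit the superscript $L$ and work on $[0,\tau]$. The field $v=u-z$ satisfies $v(0)=0$ and
\[
\partial_tv=(\Delta-\alpha)v-\omega u^\perp-\nabla\big(p+\tfrac12|u|^2\big),\qquad p=(-\Delta)^{-1}\nabla\cdot\nabla\cdot(u\otimes u).
\]
Fix $n\ge N$. Set $\ell=n^q$, $\varrho(x)=\la e^{-n}x\ra^{1/4}$ and $\theta_x=\chi((\cdot-x)/\ell)$, and define
\[
\mathcal E(t,x)=\ell^{-1}\|\theta_xv(t)\|_{L^2},\qquad\mathcal Y(t)=\sup_x\frac{\mathcal E(t,x)}{\varrho(x)}<\infty .
\]
Note that $\varrho(y)\le\varrho(x)\la(y-x)/\ell\ra^{1/4}$. We have
\begin{equation}\label{two}
\ell^{-1}\|u\|_{L^2(B(y,\ell))}\le C\varrho(y)(\mathcal Y+n^m),\qquad|u(y)|^2\le C\ell\big(|u(y)|+\varrho(y)\big).
\end{equation}
The first bound follows from \eqref{good}. The second follows from $|u|\le\Lambda^q$: if $|y|\le e^{2n}$ then $\Lambda(y)^q\le C\ell$, and otherwise $\Lambda(y)^{2q}\le C|y|^{1/8}\le C\varrho(y)$.

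Fix $x$. Split $p=p_1+p_2$, where $p_1$ is generated by the restriction of $u\otimes u$ to $B(x,4\ell)$. The Riesz transforms are bounded on $L^2$, so \eqref{two} gives
\[
\|p_1\|_{L^2}+\big\||u|^2\big\|_{L^2(B(x,4\ell))}\le C\ell^2\varrho(x)(\mathcal Y+n^m).
\]
Covering the exterior of $B(x,4\ell)$ by balls of radius $\ell$ and using \eqref{two} again,
\[
\sup_{B(x,2\ell)}|\nabla p_2|\le C\int_{|y-x|>4\ell}\frac{|u(y)|^2}{|y-x|^3}\,dy\le C\varrho(x)(\mathcal Y+n^m).
\]
Apply \eqref{good} with the index $n'=\lceil\ln(e^n+|x|)\rceil+1$, for which $B(x,2\ell)\subset B_{e^{n'}}$. H\"older's inequality yields
\[
\ell^{-1}\big\|\omega|z|\big\|_{L^2(B(x,2\ell))}\le C(n')^{m+1}\le Cn^{m+1}\varrho(x).
\]

Since $v\cdot u^\perp=v\cdot z^\perp$, the local energy inequality reads
\begin{align*}
\frac12\frac d{dt}\int\theta_x^2|v|^2\le{}&\int|\nabla\theta_x|^2|v|^2-\int\theta_x^2\,\omega\,v\cdot z^\perp\\
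&+2\int\theta_x\big(p_1+\tfrac12|u|^2\big)\,v\cdot\nabla\theta_x-\int\theta_x^2\,v\cdot\nabla p_2 .
\end{align*}
Divide by $\ell^2$ and insert the preceding bounds. We find
\[
\partial_t\mathcal E(t,x)^2\le C\varrho(x)^2\big(\mathcal Y(t)^2+n^{2m+2}\big).
\]
By Gronwall's lemma, $\mathcal Y\le Cn^{m+1}$ on $[0,\tau]$.

Given $x$, take $n=\lceil\Lambda(x)\rceil$, so that $\varrho(x)\le2$. Apply \eqref{dy2} with $r=\ell^{1/2}$ and the exponent $n+1$. By \eqref{good} and \eqref{two},
\[
|u(t,x)|\le Cr^{-1}\|u\|_{L^2(B(x,\ell))}+Crn\le Cn^{q/2+m+1}=Cn^{q-1}\le\frac CN\Lambda(x)^q .
\]
For $N>2C$, this gives $|u|\le\Lambda^q/2$ on $[0,\tau]$. By continuity, $\tau=T$.
\end{proof}

\subsection{Existence and uniqueness of a global solution}

\begin{theorem}\label{th-col}
Let $\alpha\ge0$, assume {\bf (h1)} and {\bf (h2)}, and define $z$ by \eqref{mild}. There is a continuous random field $u$, adapted to the completed filtration generated by $u_0$ and $W$, such that the following holds almost surely for every $T>0$.
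\begin{enumerate}
\item The field $u$ satisfies \eqref{mild}, and
\[
\sup_{(t,x)\in[0,T]\times\RR^2}\frac{|u(t,x)|}{\Lg(x)^{2m+4}}<\infty .
\]
\item It is the only solution on $[0,T]$ with datum $z$. In particular, it is the only continuous solution of \eqref{mild} that is bounded by a multiple of $\la x\ra^{1/200}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal A_N$ be the set of pairs $(z,u)\in\EE_T^2$ of divergence free fields such that, on $[0,T]$,
\[
|z|\le C_1\Lambda^m,\quad|u|\le\Lambda^q,\quad\|\curl u\|_{L^n(B_{e^n})}\le C_1n^\gamma\ \ (n\ge N),\quad u=z-\cB(u\otimes u).
\]
By Propositions \ref{vort} and \ref{vel}, $(z^L,u^L)\in\mathcal A_N$ with probability at least $1-4e^{-N}$. By \eqref{dy2}, convergence in $\EE_T^2$ of elements of $\mathcal A_N$ implies locally uniform convergence of $u$. It follows that $\mathcal A_N$ is closed, and that $u$ is continuous for $(z,u)\in\mathcal A_N$.

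By \eqref{time}, the differences $u-z$ with $(z,u)\in\mathcal A_N$ form a relatively compact subset of $\EE_T$. Moreover, $z^L\to z$ in probability in $\EE_T$. This follows from dominated convergence at each point and the bounds on increments in the proof of Proposition \ref{vort}. Hence the laws of $(z^L,u^L)$ are tight. Any limit point $\pi$ has the law of $z$ as first marginal and satisfies $\pi(\mathcal A_N)\ge1-4e^{-N}$.

If $(z,u)\in\mathcal A_N$, then $u$ is a solution with datum $z$. To check {\bf (G)}, set
\[
b=\chi_n(\varphi_{1/n}*u),\qquad y=\chi_n(u-\varphi_{1/n}*u),\qquad h=0 .
\]
For large $n$, we have $\|b\|_\infty\le n^{q+1}$, and \eqref{dy2} with the exponent $n+1$ gives $\|y\|_\infty\le Cn^{\gamma-1}$. Choose $R=2^i/n$ in $[n^q,2n^q)$. Then $|\nabla\varphi_R*u|\le C$ on $B_{2e^n}$. Summing \eqref{dy} over the $O(\ln n)$ dyadic scales between $1/n$ and $R$, we get
\[
\|\nabla b\|_\infty\le Cn^\gamma\ln n\le n .
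\]
Thus {\bf (G)} holds, and Lemma \ref{yw} completes the proof.
\end{proof}

\section{Examples}\label{s-ex}

\subsection{Forced turbulence}
Hypothesis {\bf (h1)} holds when $\Gamma$ is a finite measure carried by a bounded band of wave numbers. It also holds for the Bessel spectra $\Gamma(dk)=(1+|k|^2)^{-s}dk$ with $s>2$. Theorem \ref{th-col} then gives a unique global solution, with or without friction, for a fluid that starts at rest or from any bounded velocity with bounded vorticity.

\subsection{Gaussian initial values}
Let $u_0$ be a centred, homogeneous, divergence free Gaussian field whose spectral measure $\Gamma_0$ satisfies $\int(1+|k|^3)\,\Gamma_0(dk)<\infty$. By Lemma \ref{kol}, {\bf (h2)} holds with $m=1$ and $\gamma=1/2$.

Theorem \ref{th-col} applies, including the case $W=0$. Any homogeneous continuous solution of \eqref{mild} such that $\sup_{[0,T]\times B_1}|u|$ has all moments grows more slowly than $\la x\ra^{1/200}$, by the Borel--Cantelli lemma. It therefore coincides with our solution. In this class, the homogeneous statistical solution is unique.

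The class of solutions in Definition \ref{def} is invariant under translations, so by uniqueness the solution map commutes with them. Hence $u$ is ergodic, or mixing, under spatial translations whenever $(u_0,W)$ is. The same argument applies to Theorem \ref{th-white} when $\alpha>0$.

\section{Appendix: two standard lemmas}\label{s-app}

The first lemma is Kolmogorov's estimate, with a constant that does not depend on $p$.

\begin{lemma}\label{kol}
Let $p\ge12$ and $R,\Theta\ge1$. Let $g$ be a continuous random field such that
\[
\|g(\zeta)\|_p\le A,\qquad\|g(\zeta)-g(\zeta')\|_p\le A(\Theta|\zeta-\zeta'|)^{1/2}
\]
for $\zeta,\zeta'\in[0,T]\times B_{R+1}$ with $|\zeta-\zeta'|\le1$. Then
\[
\Big\|\sup_{[0,T]\times B_R}|g|\Big\|_p\le C(T)\,A\,(\Theta^3R^2)^{1/p}.
\]
\end{lemma}

\begin{proof}
Cover $[0,T]\times B_R$ by $C(T)\Theta^3R^2$ boxes of diameter at most $1/\Theta$. On each box, dyadic chaining bounds the $L^p(\Omega)$ norm of the supremum by $A+CA\sum_i2^{3i/p-i/2}\le CA$. Now sum the $p$-th powers.
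\end{proof}

The second lemma is a form of the argument of Yamada and Watanabe.

\begin{lemma}\label{yw}
Let $\pi$ be a probability measure on $\EE_T^2$ whose first marginal is the law of $z$. Suppose that, for $\pi$-almost every $(z',u')$, $u'$ is a solution with datum $z'$ and satisfies {\bf (G)}. Then there is a Borel map $\Phi_T$ such that, almost surely, $u=\Phi_T(z)$ is the only solution with datum $z$. The pair $(z,u)$ has law $\pi$, and $u$ is adapted to the completed filtration of $z$.
\end{lemma}

\begin{proof}
Disintegrate $\pi$ with respect to $z'$. By Theorem \ref{uni}, almost every conditional law is a Dirac mass at the only solution with datum $z'$. This defines $\Phi_T$. The same argument applies to the restrictions to $[0,t]$. By uniqueness, $u|_{[0,t]}=\Phi_t(z|_{[0,t]})$ almost surely.
\end{proof}

\end{document}
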